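\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsthm,amsmath}

\newcommand{\At}{\mathbf{At}_T}
\newcommand{\C}{\mathfrak C}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pcl}{\mathrm{pcl}}
\newcommand{\fr}{\mathrel{\downarrow}}
\newcommand{\res}{\mathord\restriction}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Many atomic models in $\aleph_1$ from the failure of $\omega$-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

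\begin{document}
\maketitle

\section{Introduction}

A complete sentence of $L_{\omega_1,\omega}$ can be replaced, without changing the number of its models in any cardinality, by the class $\At$ of atomic models of a complete first order theory $T$ in a countable language \cite[Chapter 6]{Ba}. We work with such classes. The class $\At$ is \emph{$\omega$-stable} if only countably many complete types over a countable atomic model are realized in its atomic extensions. Building on work of Keisler \cite{Ke}, Shelah \cite{Sh83} showed that, assuming $2^{\aleph_0}<2^{\aleph_1}$, a class that is not $\omega$-stable has $2^{\aleph_1}$ models of size $\aleph_1$.

Our main theorem, Theorem~\ref{big}, removes the assumption: \emph{in ZFC, if $\At$ is not $\omega$-stable, then it has $2^{\aleph_1}$ pairwise non-isomorphic models of size $\aleph_1$.} In particular, $\aleph_1$-categoricity implies $\omega$-stability. It follows that $\aleph_1$-categoricity of a complete sentence of $L_{\omega_1,\omega}$ is absolute, which answers a question publicized in \cite{Ba12}. The analogous theorem for $L(Q)$ fails under Martin's Axiom, by an example of Shelah \cite[Chapter 17]{Ba}.

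The conclusion was known in ZFC under several stronger hypotheses. Baldwin, Laskowski and Shelah \cite{BLS16} obtained it when the pseudo-minimal types are not dense. (Their models are also full, which we do not claim.) They later obtained it when the class is not ranked \cite{BLS25}, and when there are uncountably many constrained types \cite{BLS24}. Laskowski and Shelah \cite{LS} obtained it when the class is not pcl-small. Each of these hypotheses implies the failure of $\omega$-stability; see Remark~\ref{earlier}. In \cite{BLS24}, $\omega$-stability is derived from $\aleph_1$-categoricity together with the existence of a model of size $(2^{\aleph_0})^+$.

Section~\ref{closure} generalizes the pseudo-algebraic closure of \cite{BLS16}. Section~\ref{criteria} gives two ways of coding stationary sets. The first extends the main theorem of \cite{BLS25}, and uses the idea of `catching' from \cite{BLS16}. The second uses a configuration modelled on Baumgartner's order types \cite{Bau}. Section~\ref{indep} develops an independence relation for \emph{tight} tuples, a notion close to the $\theta$-domination of \cite{BLS25}. Section~\ref{morass} contains the central construction. It shows that if there are few models, then a certain notion of largeness, for properties of two tuples with nearly equal types, is countably additive. Otherwise we code reals into models built along a morass. The use of disjoint sets of splitting levels to separate models, and the division into cases by cardinal arithmetic, come from \cite{LS}. Duplicating generators one at a time is an idea from \cite{BL}. In Section~\ref{final}, countable additivity yields the second configuration of Section~\ref{criteria}, and the theorem follows.

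\section{A family of closure operators}\label{closure}

Fix a complete theory $T$ in a countable language that has an atomic model. \emph{Model} means atomic model of $T$, and $\C$ is the countable one. Every countable atomic set embeds in $\C$, and finite elementary maps in $\C$ extend to automorphisms. The letters $B,C,W$ denote finite sets, and $d,e,u,v,w,z$ denote finite tuples. Juxtaposition denotes union, and $d\equiv_C e$ means $\tp(d/C)=\tp(e/C)$. To \emph{move} $B$ over $C$ is to replace it by its image under an automorphism fixing $C$ pointwise. Notions concerning finite sets are defined in $\C$. They depend only on types, so they make sense in any atomic set. We say that $\At$ has \emph{few models} if it has fewer than $2^{\aleph_1}$ models of size $\aleph_1$ up to isomorphism.

A type over a model is \emph{constrained} if it does not split over some finite subset. An extension $M\preceq M'$ is constrained if each tuple from $M'$ has a constrained type over $M$.

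\begin{Fact}\label{known}
\begin{enumerate}
\item If $2^{\aleph_0}<2^{\aleph_1}$ and $\At$ has few models, then $\At$ is $\omega$-stable \textup{(\cite{Sh83}; see \cite[Chapter 18]{Ba})}.
\item If $\At$ has few models, then only countably many constrained types over a countable model are realized in atomic extensions \textup{\cite[\S2]{BLS24}}.
\item A composite of constrained extensions is constrained. If $\At$ is $\omega$-stable, then all extensions are constrained \textup{\cite[\S2]{BLS24}}.
\end{enumerate}
\end{Fact}

\begin{Definition}
Let $\Theta$ be a set of formulas $\vartheta(x,y)$, with $x$ a single variable. A submodel $M\preceq N$ is \emph{closed} if $\vartheta(N,c)\subseteq M$ for all $\vartheta\in\Theta$ and all $c$ from $M$. Put $a\in\cl(B)$ if $a$ lies in every closed submodel of $\C$ containing $B$. The closure of an infinite set is the union of the closures of its finite subsets.

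A tuple $d$ \emph{drops} from $C$ to $B\supseteq C$ if there are $B_0$ with $C\subseteq B_0\subseteq B$ and $c\in B$ with $c\in\cl(B_0d)\setminus\cl(B_0)$.
\end{Definition}

For $\Theta=\emptyset$, $\cl$ is the pseudo-algebraic closure $\pcl$. In general $\cl$ is a closure operator, and a submodel is closed exactly when it contains its closure. Closedness is preserved by composition and by unions of chains. We also have \emph{extension}: if $a\notin\cl(C)$, then any $B$ can be moved over $C$ so that $a\notin\cl(CB)$. Indeed, move $B$ into a closed model that contains $C$ and omits $a$.

The following is proved in ZFC.

\begin{Theorem}\label{big}
If $\At$ is not $\omega$-stable, then it has $2^{\aleph_1}$ pairwise non-isomorphic models of size $\aleph_1$.
\end{Theorem}

\section{Two criteria for many models of power $\aleph_1$}\label{criteria}

\subsection{Iterated ultrapowers}

We combine the iterated ultrapowers of \cite{BLS16} with extensions that have no least new ordinal, as in \cite{Hu}. The use of special trees for absoluteness goes back to \cite{Sh78}.

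Let $N$ be a model with universe $\omega_1$. Suppose we are given a filtration $\langle M_\alpha:\alpha<\omega_1\rangle$ of $N$, that is, a continuous chain of countable elementary submodels with union $N$, and some further data of size at most $\aleph_1$. Collapse a countable elementary submodel of a large $V_\lambda$ containing these objects. Force $\mathrm{MA}_{\aleph_1}$ over it by c.c.c.\ forcing, and let $\HH_0$ be the $H(\omega_2)$ of the extension. The properties of the data that we use are unaffected by this forcing. In $\HH_0$, every tree of size $\aleph_1$ without an uncountable branch is a countable union of antichains \cite{BMR}.

For $X\subseteq\omega_1$ we build a continuous elementary chain $\langle\HH_\beta:\beta\le\omega_1\rangle$. Let $\HH_{\beta+1}$ be the ultrapower of $\HH_\beta$ by an ultrafilter $U_\beta$ on its $\omega_1$, formed with the functions in $\HH_\beta$. Call a subset of $\omega_1$ in $\HH_\beta$ \emph{positive} if it is stationary there, when $\beta\in X$, and if it is uncountable there, when $\beta\notin X$. We generate $U_\beta$ by a decreasing $\omega$-sequence of positive sets. So we can meet countably many requirements, provided each can be met by shrinking an arbitrary positive set. We require that each function with countable range be constant on a member of $U_\beta$. When $\beta\in X$, we require the same of each regressive function.

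Thus all $\HH_\beta$ are $\omega$-models, and countable sets acquire no new elements. The set $J_\beta$ of countable ordinals of $\HH_\beta$ is a proper initial segment of $J_{\beta+1}$. If $\beta\in X$, then $[\mathrm{id}]$ is the least new ordinal. Elements of $\HH_{\omega_1}$ are called \emph{internal}, and we continue to write $M_\alpha$ for the internal filtration. The internal version of $N$ is an atomic model $N^X$ of size $\aleph_1$. It is filtered by the models $N_\gamma=N_\gamma^X=\bigcup\{M_\alpha:\alpha\in J_\gamma\}$.

For a sequence $f=\langle f_\xi:\xi<\omega_1\rangle$ of $n$-tuples from $N$ and $Z\subseteq\omega_1$, let $\mathcal T(f,Z)$ be the tree of pairs $(\alpha,\tp(f_\xi/M_\alpha))$ with $\alpha\le\xi\in Z$, ordered by restriction. Say that $f$ \emph{converges} on $Z$ to a type $q$ over $N$ if, for each $\alpha$, all but countably many $\xi\in Z$ have $f_\xi\models q\res M_\alpha$.

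\begin{Lemma}\label{iterate}
The ultrafilters can be chosen so that the following hold for all $\gamma\notin X$.
\begin{enumerate}
\item There is no least internal ordinal above $J_\gamma$.
\item Each internal $\mu:\omega_1\to\omega_1$ that maps $J_\gamma$ into itself is dominated on $J_\gamma$ by a function in $\HH_\gamma$.
\item If $b$ is from $N^X$ and $\tp(b/M_\alpha)$ is realized in $N_\gamma$ for each $\alpha\in J_\gamma$, then $\tp(b/N_\gamma)$ is realized in $N_{\gamma+1}$.
\item For each sequence $f\in\HH_\gamma$ of $n$-tuples from $N$ there is $Z\in U_\gamma$ such that, in $\HH_\gamma$, either $f$ converges on $Z$ or $\mathcal T(f,Z)$ is a countable union of antichains.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Given $f:\omega_1\to\omega_1$, any uncountable set has an uncountable subset on which $f$ is constant, or is one-to-one and pointwise above another one-to-one function. So below each new ordinal there is another.

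(2) At a stage $\beta\ge\gamma$, consider a sequence $\langle f_\xi\rangle\in\HH_\beta$ of functions from $\omega_1$ to $\omega_1$, and a positive $Z$. Let $\nu(\alpha)\le\omega_1$ be least such that $\{\xi\in Z:f_\xi(\alpha)>\nu(\alpha)\}$ is not positive. If $\nu$ maps $J_\gamma$ into itself, keep $Z$; then $\nu$ dominates $[f]$ on $J_\gamma$. Otherwise fix $\alpha\in J_\gamma$ with $\nu(\alpha)\notin J_\gamma$. We shrink $Z$ so as to make $[f](\alpha)\notin J_\gamma$. If $\beta=\gamma$, make $\xi\mapsto f_\xi(\alpha)$ one-to-one. If $\beta>\gamma$, use (1) to choose $s\in J_\beta\setminus J_\gamma$ below $\nu(\alpha)$, and make $f_\xi(\alpha)>s$. Now (2) follows by induction on the stage at which $\mu$ appears.

(3) At a stage $\beta>\gamma$, consider a sequence $f$ of tuples and a positive $Z$. The set of $\alpha$ such that $\tp(f_\xi/M_\alpha)$ is constant on some positive subset of $Z$ is an initial segment of $\omega_1$ in $\HH_\beta$. If it includes $J_\gamma$, then by (1) it has an element $s\notin J_\gamma$, and we pass to the corresponding subset. Hence, if $b=[f]$ satisfies the hypothesis of (3), then $\tp(b/N_\gamma)$ is realized in $N_\beta$. Again use induction.

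(4) If $\mathcal T(f,Z)$ has an uncountable branch, then $f$ converges on an uncountable subset of $Z$. If not, apply Martin's Axiom.
\end{proof}

There are $2^{\aleph_1}$ subsets of $\omega_1$ with pairwise stationary differences. So to produce $2^{\aleph_1}$ models it suffices to refute the existence of an isomorphism $h:N^X\to N^Y$ when $X\setminus Y$ is stationary. Given $h$, we write $S$ for the stationary set of limit $\gamma\in X\setminus Y$ with $h[N^X_\gamma]=N^Y_\gamma$.

\subsection{A chain condition}

\begin{Lemma}\label{descent}
Suppose $\At$ has few models. Fix $\Theta$, a tuple $d$, and a nonempty family $\B$ of finite subsets of $\C$. Assume that for each $B\in\B$:
\begin{enumerate}
\item every consistent formula over $B$ is realized in some member of $\B$ containing $B$;
\item $Bc\in\B$ whenever $c\in\cl(B)$.
\end{enumerate}
Then there is $C\in\B$ such that $d$ does not drop from $C$ to any larger member of $\B$.
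\end{Lemma}

\begin{proof}
Suppose not. We may close $\B$ under automorphisms fixing $d$. Say that $d$ is \emph{deep} over a set if each finite subset is contained in a member of $\B$. This depends only on types.

We build a continuous chain $\langle M_\alpha:\alpha<\omega_1\rangle$ of countable models, each closed in the next. If $\beta$ is not a limit, choose $M_{\beta+1}$ so that whenever $B\subseteq M_\beta$ and $c\notin\cl(B)$, the type $\tp(c/B)$ is realized in $M_{\beta+1}\setminus M_\beta$. This takes $\omega$ closed extensions.

Let $\delta$ be a limit, and enumerate both $M_\delta$ and $\C$ in type $\omega$. We choose increasing sets $B_n\in\B$, increasing ordinals $\beta_n<\delta$, and an elementary map $\sigma$ with $\sigma B_n\subseteq M_{\beta_n+1}$. Given $B_n$, take $B_n\subseteq B'\subseteq B''\in\B$ and $c\in B''$ with $c\in\cl(B'd)\setminus\cl(B')$. Extend $\sigma$ to map $B'$ into $M_{\beta_n+1}$. Choose a successor $\beta_{n+1}>\beta_n$ such that $M_{\beta_{n+1}}$ contains the $n$th element of $M_\delta$. Extend $\sigma$ to map $B''$ into $M_{\beta_{n+1}+1}$, with $\sigma c\notin M_{\beta_{n+1}}$. Using (1), enlarge $B''$ within $\B$ and put the $n$th element of $M_\delta$ in the range of $\sigma$. If some larger member of $\B$ contains the $n$th element of $\C$, pass to it, still mapping into $M_{\beta_{n+1}+1}$. The result is $B_{n+1}$.

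Then $\sigma$ maps $M=\bigcup B_n$ onto $M_\delta$, and $M$ contains every $c\in\C$ such that $d$ is deep over $Mc$. By (2), $M$ is closed. Extend $\sigma$ to an isomorphism from $\C$ onto a model $M_{\delta+1}$, and put $d_\delta=\sigma d$. Since $M_{\delta+1}$ is closed in $N=\bigcup M_\alpha$, we have in $N$:
\begin{itemize}
\item[(a)] $d_\delta$ is deep over $M_\delta$, and $M_\delta$ contains each $c\in\cl(M_\delta d_\delta)$ such that $d_\delta$ is deep over $M_\delta c$;
\item[(b)] the $\beta_n$ are cofinal in $\delta$, and $\cl(M_{\beta_n+1}d_\delta)$ meets $M_\delta\setminus M_{\beta_{n+1}}$ for each $n$.
\end{itemize}

Iterate, and suppose $h:N^X\to N^Y$ is an isomorphism. Let $\gamma\in S$ be a limit point of $S$. Let $\delta$ be the least new ordinal at stage $\gamma$ of the iteration for $X$, and put $e=h(d_\delta)$. For each large $\gamma'<\gamma$, apply (b) to the last $n$ such that $\beta_n\in J_{\gamma'}$ in that iteration. This gives, in $N^Y$,
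\[
\cl(N_{\gamma'}e)\cap N_\gamma\ne N_{\gamma'}\quad\text{for all large }\gamma'\in S\cap\gamma.\tag{$*$}
\]
Now work in the iteration for $Y$. By (a) and Lemma~\ref{iterate}(1), $e$ is deep over $M_s$ for some internal $s$ above $J_\gamma$. By (a) again, $\cl(N_\gamma e)\cap M_s=N_\gamma$. Let $\mu(\alpha)$ be least such that $\cl(M_\alpha e)\cap M_s\subseteq M_{\mu(\alpha)}$. For $\alpha\in J_\gamma$, $\mu(\alpha)$ is at most every ordinal above $J_\gamma$, so it lies in $J_\gamma$. By Lemma~\ref{iterate}(2), $\mu$ is dominated on $J_\gamma$ by a function that belongs to $\HH_{\gamma'}$ for all large $\gamma'<\gamma$. This contradicts $(*)$. So there are $2^{\aleph_1}$ models, contrary to assumption.
\end{proof}

\subsection{Ladders of types}

\begin{Lemma}\label{ladder}
Let $N$ be a model with a filtration $\langle M_\alpha\rangle$. Let $\langle P_\alpha:\alpha<\omega_1\rangle$ be a continuous increasing sequence of countable sets of complete $n$-types over $N$. Suppose that for each limit $\delta<\omega_1$ there is $a_\delta$ in $N$ such that, for $\alpha\le\delta$,
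\[
a_\delta\models q\res M_\alpha\text{ for some }q\in P_\alpha\quad\Longleftrightarrow\quad\alpha<\delta.
\]
Then $\At$ has $2^{\aleph_1}$ models of size $\aleph_1$.
\end{Lemma}

\begin{proof}
Iterate, and suppose $h:N^X\to N^Y$ is an isomorphism. For $\gamma\in S$, let $\delta$ be the least new ordinal at stage $\gamma$ for $X$. Let $b_\gamma$ and $Q_\gamma$ be the images under $h$ of $a_\delta$ and $P_\delta$. The $Q_\gamma$ are countable sets of types over $N^Y$, and each member of $P_\delta$ comes from a stage before $\gamma$. For $\gamma<\gamma'$ in $S$, the tuple $b_{\gamma'}$ realizes the restriction to $N_\gamma$ of a member of $Q_\gamma$, while $b_\gamma$ does not. In particular,
\[
b_\gamma\not\equiv_{N_\gamma}b_{\gamma'}.\tag{$**$}
\]

Work in the iteration for $Y$. Only countably many types over each $N_\gamma$ are realized by the later $b_{\gamma'}$. So, after intersecting $S$ with a club, each $b_\gamma$ satisfies the hypothesis of Lemma~\ref{iterate}(3). Replace $b_\gamma$ by a tuple in $N_{\gamma+1}$ with the same type over $N_\gamma$. Then $b_\gamma=[f]_{U_\gamma}$ for some $f\in\HH_\gamma$, and Lemma~\ref{iterate}(4) gives a set $Z\in U_\gamma$. By Fodor's Lemma we may shrink $S$ so that $f$, $Z$, and the limit type or the partition into antichains, are independent of $\gamma$.

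If $f$ converges on $Z$ to $q$, then $b_\gamma\models q\res N_\gamma$ for all $\gamma\in S$. This contradicts $(**)$. So the internal tree $\mathcal T(f,Z)$ is a countable union of antichains. Let $\gamma^+$ be the next element of $S$ after $\gamma$. By Fodor's Lemma there is a single type $q$ such that $b_{\gamma^+}\models q\res N_\gamma$ for uncountably many $\gamma$. Now $b_{\gamma^+}=f_\xi$ for an internal $\xi\in Z$ above $J_\gamma$. Hence the restrictions $q\res M_\alpha$ form an uncountable chain in $\mathcal T(f,Z)$. This is impossible, since $\HH_{\omega_1}$ is an $\omega$-model.
\end{proof}

\section{A notion of independence}\label{indep}

From now until the proof of Theorem~\ref{big} is complete, assume that \emph{$\At$ has few models and is not $\omega$-stable}. By Fact~\ref{known}(1), $2^{\aleph_0}=2^{\aleph_1}>\aleph_1$. So even after finitely many constants are named, there are fewer than $2^{\aleph_0}$ models of size $\aleph_1$.

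By Fact~\ref{known}(2) there is $M_0\preceq\C$ such that $\C$ is not constrained over $M_0$. Let $M^*\preceq\C$ be a maximal constrained extension of $M_0$. Then $M^*\neq\C$, and by Fact~\ref{known}(3), $M^*$ has no proper constrained extension inside $\C$. From now on, $\Theta$ is the set of all $\vartheta(x,y)$ such that $\vartheta(\C,c)\subseteq M^*$ for every $c$ from $M^*$. Thus $M^*$ is closed.

Pick $a\notin M^*$, and apply Lemma~\ref{descent} to $a$ and $\{B:a\notin\cl(B)\}$. Name the resulting set $C$ by constants, and let $\theta$ be the set of realizations of $\tp(a/C)$. Since there is no drop, $\cl$ satisfies exchange on $\theta$ over every finite set. So we may speak of \emph{independent} tuples $\bar a,\bar b$ from $\theta$. Applying extension to one coordinate at a time gives the following, which we use without comment. If $\bar a$ is independent over $C$, then any $B$ can be moved over $C$ so that $\bar a$ is independent over $CB$. Equivalently, we may move $\bar a$ instead.

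\begin{Definition}
A tuple $d$ is \emph{tight} over $C$ with \emph{basis} $\bar a$ if $\bar a\subseteq\theta\cap\cl(Cd)$ is independent over $C$, and
\[
\theta\cap\cl(Bd)\subseteq\cl(B\bar a)\quad\text{whenever $B\supseteq C$ and $\bar a$ is independent over $B$.}
\]
We then say that $d$ is \emph{free from $B$ over $C$}, written $d\fr_C B$, if $\bar a$ is independent over $CB$. The set $B$ may be infinite here.
\end{Definition}

Any maximal tuple from $\theta\cap\cl(Cd)$ that is independent over $C$ is a basis, and freeness does not depend on the choice. If $d\fr_CB$, then $d$ is tight over $CB$ with the same basis.

\begin{Lemma}\label{calculus}
\begin{enumerate}
\item If $d$ is tight over $C$ with basis $\bar a$, and $\bar a\bar b$ is independent over $B\supseteq C$, then $\bar b$ is independent over $Bd$. Hence $\fr_C$ is symmetric on tuples that are tight over $C$.
\item If $d$ is tight over $C$ with basis $\bar a$, and $e$ is tight over $Cd$ with basis $\bar b$, then $de$ is tight over $C$ with basis $\bar a\bar b$.
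\item \textup{(Lifting)} Let $u\subseteq e$ both be tight over $C$. A basis of $u$ extends to a basis of $e$ by a tuple that is independent over $Cu$. So $e\fr_CB$ implies $u\fr_CB$. Conversely, if $u\fr_CB$, then $B$ can be moved over $Cu$ so that $e\fr_CB$.
\item \textup{(Tightening)} If $\bar a\subseteq\theta\cap\cl(Cd)$ is independent over $C$, then $d$ is tight with basis $\bar a$ over some $B\supseteq C$.
\item If $e$ is tight over $C$ and $u\subseteq e$, then $u$ is tight over some $B\supseteq C$ with $e\fr_CB$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), apply the definition to each set $Bb_{<j}$. For (2), let $\bar a\bar b$ be independent over $B\supseteq C$. By (1), $\theta\cap\cl(Bde)\subseteq\cl(Bd\bar b)$. Since $\bar a$ is independent over $B\bar b$, we have $\theta\cap\cl(B\bar bd)\subseteq\cl(B\bar a\bar b)$. Part (3) follows from (1) and extension.

For (4), apply Lemma~\ref{descent} to the family of $B\supseteq C$ over which $\bar a$ is independent. If $B$ is in this family and $c\in\theta\cap\cl(Bd)\setminus\cl(B\bar a)$, then $Bc$ is in the family by exchange, and $d$ drops.

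For (5), write a basis of $e$ as $\bar a^0\bar a^1$, with $\bar a^0$ maximal independent over $Cu$. Choose $\bar b^0\bar b^1\equiv_{Cu}\bar a^0\bar a^1$ with $\bar b^0$ independent over $Ce$, and put $B=C\bar b^0$. Then $e\fr_CB$. The tuple $\bar b^1$ lies in $\cl(Bu)$ and is independent over $B$, while $\bar a^0$ is independent over $Bu$. Counting lengths, $\bar b^1\bar a^0$ is a basis of $e$ over $B$. Now let $\bar b^1$ be independent over $B'\supseteq B$, and let $c\in\theta\cap\cl(B'u)$. Move $B'c$ over $Bu\bar b^1$ so that $\bar a^0$ is independent over $B'cu$. Tightness of $e$ gives $c\in\cl(B'\bar b^1\bar a^0)$, and exchange gives $c\in\cl(B'\bar b^1)$.
\end{proof}

\begin{Definition}
Let $u$ be tight over $C$. A \emph{free extension} of $\tp(u/C)$ is a type $\tp(u'/B)$ with $B\supseteq C$, $u'\equiv_Cu$ and $u'\fr_CB$. The type $\tp(u/C)$ is \emph{stationary} if it has a unique free extension to each $B\supseteq C$. It is \emph{perfect} if no free extension is stationary. It is \emph{minimal} if it is perfect and there is no $B$ such that $u$ drops from $C$ to $B$ and $\tp(u/B)$ is tight and perfect.
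\end{Definition}

All three properties pass to free extensions. A perfect type has a nonempty basis, since otherwise $\tp(u/Cu)$ would be a stationary free extension.

\begin{Lemma}\label{minimal}
There is a minimal type.
\end{Lemma}

\begin{proof}
It suffices to find a perfect type $\tp(u/C)$. We can then apply Lemma~\ref{descent} to the family of sets over which $u$ is tight and perfect. So suppose every tight type has a stationary free extension.

An element of $\theta$ is tight, with itself as basis. Hence there is a complete formula $\vartheta(x,y)$, satisfied by some $(a,c)$, such that $c$ includes the constants, $a\in\theta\setminus\cl(c)$, and $\tp(a/c)$ is stationary. Then $\vartheta\notin\Theta$. So, after replacing $M^*$ by a conjugate, we may assume that $c$ is from $M^*$ and $a\notin M^*$.

Call a tuple $d$ containing $a$ \emph{good} if, over some finite $B\subseteq M^*$ containing $c$, it is tight with basis $a$ and has stationary type. Since $M^*$ is closed, $d\fr_BM^*$. So $\tp(d/M^*)$ does not split over $B$, and $B$ may be enlarged within $M^*$. Let $b$ realize a given consistent formula over $Bd$. By tightening and our supposition, $db$ is tight with basis $a$ and stationary over some $B'\supseteq B$. Choose $B''\equiv_BB'$ inside $M^*$. By stationarity $dB''\equiv_BdB'$, so the formula has a realization $b'$ with $db'$ good. Starting from $a$ and repeating this, we obtain a proper constrained extension of $M^*$ inside $\C$. This is a contradiction.
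\end{proof}

Fix a minimal type $p$, and name its domain by constants. A family of realizations of $p$ is \emph{free over} a set if their bases are jointly independent over that set. A finite family that is free over $B$ is tight over $B$, by Lemma~\ref{calculus}(1),(2).

\begin{Lemma}\label{split}
If $u,v\models p$ and $uv$ is free over $B$, then $u\not\equiv_{B'}v$ for some $B'\supseteq B$ over which $uv$ is free.
\end{Lemma}

\begin{proof}
Suppose not. Let $u_1,u_2$ realize free extensions of $\tp(u/Bv)$ to a set $B'$. Choose $v'\equiv_{Bu_1}v$ free over $B'u_1u_2$. Each $u_iv$ is free over $Bv'$, so $u_1\equiv_{Bv'}v\equiv_{Bv'}u_2$. Thus $u_2v'\equiv_Bu_1v'\equiv_Buv$. Each $u_iv'$ is free over $B'$, so $u_1\equiv_{B'}v'\equiv_{B'}u_2$. Hence $\tp(u/Bv)$ is stationary, although $p$ is perfect.
\end{proof}

\section{The construction along a morass}\label{morass}

\subsection{Frames and boxes}

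\begin{Definition}
A \emph{frame} is a pair $(B,W)$ with $B\subseteq W$ and $W$ tight over $B$. Put $(B,W)\le(B',W')$ if $B\subseteq B'$, $W\subseteq W'$ and $W\fr_BB'$. A \emph{point} over $(B,W)$ is a free extension of $p$ to $W$. A \emph{box} is a pair of points over one frame. An \emph{extension} of a point, or a \emph{sub-box} of a box, is obtained by extending the points to a larger frame.

Let $\Phi$ be a set of formulas $\phi(z;x,y)$ with parameters from $W$, where the length of $z$ may vary. A \emph{witness} for $\Phi(u,v)$ is a tuple satisfying $\phi(z;u,v)$ for some $\phi\in\Phi$.
\begin{itemize}
\item $\Phi$ \emph{fits} the box $(q,q')$ if there are a frame $(B',W')\ge(B,W)$ and realizations $u\models q$, $v\models q'$ such that $uv$ is free over $W'$ and $B'$ contains a witness for $\Phi(u,v)$.
\item $\Phi$ \emph{fills} a box if it fits every sub-box.
\item $\Phi$ \emph{touches} the point $q$ if it fills some sub-box of $(q,q)$.
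\item $\Phi$ \emph{sticks} to $q$ if it touches every extension of $q$.
\end{itemize}
We apply these terms to a single formula $\phi$ by taking $\Phi=\{\phi\}$.
\end{Definition}

Filling and failing to fit both pass to sub-boxes. Sticking and failing to touch both pass to extensions. The rest of this section proves the following.

\begin{Proposition}\label{additive}
If $\Phi$ sticks to $q$, then some $\phi\in\Phi$ sticks to an extension of $q$.
\end{Proposition}

Suppose this fails for a point $q$ over $(B,W)$. Name $B$ by constants and let $w$ enumerate $W$. We will construct $2^{\aleph_0}$ non-isomorphic models, which is a contradiction. Call any tuple conjugate to $w$ an \emph{anchor}. The point $q=q(x,w)$ and the formulas of $\Phi$ can be transported to any anchor.

Replace each $\phi(z;x,y)$ by $\phi(z;x,y)\vee\phi(z;y,x)$. This is harmless. If the disjunction fills a box, then one of the disjuncts fills a sub-box, so the disjunction touches the same points as $\phi$. List $\Phi$ as $\langle\phi_n:n<\omega\rangle$. By our supposition, for each $K$, every extension of $q$ has a further extension that no $\phi_n$ with $n<K$ touches.

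Call a box \emph{$K$-decided} if the following two conditions hold. Each $\phi_n$ with $n<K$ either fills it or does not fit it. Either some $\phi_n$ fills it, or no $\phi_n$ fills any sub-box. Every box has a $K$-decided sub-box, and sub-boxes of a $K$-decided box are $K$-decided.

\subsection{Chains}

Our finite approximations are a tight version of the striated types of \cite{BLS16}. A \emph{chain} of length $m$ is a sequence $D=(D_0\subseteq\dots\subseteq D_m)$ of finite sets, with each $D_{i+1}$ tight over $D_i$. Thus $(D_i,D_{i'})$ is a frame whenever $i\le i'$. For chains of the same length, put $D\le D'$ if $(D_i,D_{i+1})\le(D'_i,D'_{i+1})$ for all $i<m$ and $D_m\subseteq D'_m$.

\begin{Lemma}\label{repair}
Let $D$ be a chain of length $m$.
\begin{enumerate}
\item If $B\supseteq D_i$ and $D_m\fr_{D_i}B$, then $B\subseteq D'_i$ for some $D'\ge D$.
\item If $i<i'$, $(B,W)\ge(D_i,D_{i'})$ and $D_m\fr_{D_{i'}}W$, then $(B,W)\le(D'_i,D'_{i'})$ for some $D'\ge D$.
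\item Let $i<i'\le r\le m$, and let $uv\subseteq D_m$ be a pair of realizations of $p$ that is free over $D_r$. There are $D'\ge D$ and $W\equiv_{D_{i'}uv}D_r$ with $(D_i,W)\le(D'_i,D'_{i'})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\bar a_j$ be a basis of $D_{j+1}$ over $D_j$. Put $E_j=D_j$ for $j<i$, and $E_j=D_jB$ for $j\ge i$. In case (2), also add $W$ to $E_j$ for $j\ge i'$, and lengthen $\bar a_{i'-1}$ so that $\bar a_i\dots\bar a_{i'-1}$ is a basis of $W$ over $B$. By Lemma~\ref{calculus}(1), each $\bar a_j$ is independent over $E_j$.

Now treat $j=m-1,\dots,0$ in turn. Choose $G\supseteq E_j$ over which $E_{j+1}$ is tight with basis $\bar a_j$. Move $G$ over $E_{j+1}\bar a_j$ so that $\bar a_{j+1}\dots\bar a_{m-1}$ is independent over $GE_{j+1}$. Add $G$ to $E_j,\dots,E_m$. This preserves the tightness already obtained above $j$. The final sequence is the chain required in (1) and (2).

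For (3), lifting from $uv$ to $D_m$ gives $W\equiv_{D_{i'}uv}D_r$ with $D_m\fr_{D_{i'}}W$. Apply (2).
\end{proof}

A tuple that is tight over $\emptyset$ is \emph{on level $i$} if it is contained in $D_{i+1}$ and free from $D_i$ over $\emptyset$. A \emph{marked chain} has the following extra data. Some levels $i$ carry an anchor $w_i$ on level $i$. Some levels $j$ carry a \emph{generator} $g_j$ on level $j$, attached to one level $i<j$ that carries an anchor, with $g_j\models q(x,w_i)$. We require:
\begin{itemize}
\item[(G)] If $g_j$ and $g_{j'}$ are attached to the same level $i$, and $j\ne j'$, then $\Phi$ fills their box over $(D_0,D_{i+1})$, and $D_0$ contains a witness for $\Phi(g_j,g_{j'})$.
\end{itemize}
Here the box of two tuples over a frame $(B,W)$ is the pair of their types over $W$. A realization of $p$ is \emph{settled} in $D$ if, over each $D_i$, it is tight and its type is stationary or perfect.

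Given $r<m$, let $\iota^0(i)=i$. Let $\iota^1(i)=i$ for $i<r$, and $\iota^1(i)=i+m-r$ for $i\ge r$.

\begin{Lemma}\label{step}
Let $D$ be a marked chain of length $m$, and let $r<m$ and $K<\omega$. There are a marked chain $D'$ of length $2m-r$ and elementary maps $f^0,f^1:D_m\to D'_{2m-r}$, agreeing on $D_r$, with the following properties.
\begin{enumerate}
\item[(a)] For $\epsilon<2$ we have $f^\epsilon D_0\subseteq D'_0$, and $(f^\epsilon D_i,f^\epsilon D_{i+1})\le(D'_{\iota^\epsilon(i)},D'_{\iota^\epsilon(i)+1})$ for $i<m$. The marking of $D'$ consists of the two images of the marking of $D$.
\item[(b)] Let $i<i'\le r$, and let $w\subseteq D_{i'}$ be an anchor with $w\fr_\emptyset D_i$. Let $u,v\subseteq D_m$ realize $q(x,w)$, each being free over $D_r$. Then, relative to the anchor $f^0w$:
\begin{itemize}
\item the box of $(f^0u,f^1v)$ over $(D'_i,D'_{i'})$ is $K$-decided;
\item if $u=v$, then no $\phi_n$ with $n<K$ fits this box;
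\item if some $B$ with $f^0w\,f^0u\,f^1v\fr_{D'_i}B$ contains a witness for $\Phi(f^0u,f^1v)$, then $D'_i$ contains one.
\end{itemize}
\item[(c)] Every realization of $p$ in the range of $f^0$ or $f^1$ is settled in $D'$. Each of the first $m$ formulas of the language, with parameters from $D'_i\cap(f^0D_m\cup f^1D_m)$, is realized in $D'_i$ if it is consistent.
\end{enumerate}
\end{Lemma}

\begin{proof}
We maintain a chain $R\ge(D_0,\dots,D_r)$ and two conjugates $e^0,e^1$ over $D_r$ of an enumeration of $D_m$. Each is free from $R_r$ over $D_r$. Their joint type is left open until Step 4. Write $u^\epsilon$ for the copy of $u$ in $e^\epsilon$.

Suppose $i<r$, and we are given an extension of the point of $u^\epsilon$ over $(R_i,R_r)$. We can impose it as follows. Enlarge $R$ by Lemma~\ref{repair}(2), and extend the point freely to the new $R_r$. Then, by lifting, move $e^\epsilon$ over the old $R_r$ so that it is free from the new $R_r$ and $u^\epsilon$ realizes this extension. We can impose a sub-box in the same way, treating the two copies separately.

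\emph{Step 1.} Keeping $e^0=e^1$, arrange that for all $i,w,u$ as in (b), no $\phi_n$ with $n<K$ touches the point of $u^0$ over $(R_i,R_r)$.

\emph{Step 2.} Let $\bar g$ list the copies in $e^0$ of the generators on levels $\ge r$ that are attached to levels $<r$. Start with $(B,W)=(R_0,R_r)$. We give each $g$ in $\bar g$ a companion $g'$, enlarging the frame as we go. The generators and companions will stay free over $W$.

Let $V$ consist of the other members of $\bar g$ and the companions already chosen. Then $(B,WV)$ is a frame, and $\Phi$ touches the point of $g$ over it. So there are $(B',W')\ge(B,WV)$ and $g'\equiv_{WV}g$ such that $gg'$ is free over $W'$ and $\Phi$ fills the box of $(g,g')$ over $(B',W')$. The family $Vgg'$ is free over $B'W$. By lifting, move $W'$ over $B'Wgg'$ so that $Vgg'$ is free over $W'$. Take $(B',W')$ as the new frame.

At the end, the tuple $\bar g'$ of companions has the same type as $\bar g$ over $R_r$, since we can substitute one coordinate at a time. Enlarge $R$ to accommodate the last frame. By lifting, choose $e^0$ and $e^1$, both conjugate over the old $R_r$ to the old $e^0$, so that their generators extend the types of $\bar g$ and $\bar g'$ respectively. Now $\Phi$ fills the box of $(g_j^0,g_{j'}^1)$ over $(R_0,R_r)$ whenever $j,j'\ge r$ are attached to the same level below $r$. For $j=j'$ we have just arranged this, and for $j\neq j'$ it follows from (G).

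\emph{Step 3.} For all $i,w,u,v$ as in (b), impose a $K$-decided sub-box on $(u^0,v^1)$ over $(R_i,R_r)$. When $u=v$, Step 1 shows that no $\phi_n$ with $n<K$ fills this box, so none fits it.

\emph{Step 4.} We use the following observation. Let $(B,W)$ be a frame, and let $\bar u,\bar v$ be finite families, each free over $W$. Suppose that for certain pairs $(u,v)\in\bar u\times\bar v$ their box is filled by a given set of formulas. Then we can find $B'\supseteq B$ with $W\fr_BB'$, and move $\bar u$ and $\bar v$ separately over $W$, so that $\bar u\bar v$ is free over $B'W$ and $B'$ contains a witness for each of these pairs.

For one-element families this is the definition of fitting. If $\bar v=\bar v_1\bar v_2$ with both parts nonempty, apply induction to $(\bar u,\bar v_1)$ and obtain $B'$. Keeping the type of $\bar v$ over $W$, make $\bar v_2$ free over $B'W\bar v_1$. Then apply induction to $(\bar u,\bar v_2)$ over the frame $(B',B'W\bar v_1)$. This preserves the earlier witnesses. The case where $\bar u$ splits is symmetric.

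Apply the observation over $(R_0,R_r)$ to the two families of generators from Step 2. By Lemma~\ref{calculus}(3), we can then place $e^0$ and $e^1$ over their generators, keeping their types over $R_r$, so that their bases are jointly independent over $B'R_r$. Add $B'$ to every $R_i$. Let $f^\epsilon$ be the map onto $e^\epsilon$. Continue the chain $R$ by adding successively $f^0D_{r+1},\dots,f^0D_m$ and then $f^1D_{r+1},\dots,f^1D_m$. This gives a chain of length $2m-r$ that satisfies the frame conditions in (a).

\emph{Step 5.} We extend this chain finitely many times. By Lemma~\ref{repair}(3), we make each box over $(D'_i,D'_{i'})$ in (b) a sub-box of a conjugate of the corresponding box from Step 3. The conjugation fixes the anchor. In the same way we obtain the filling required by (G) for each pair $(f^0g_j,f^1g_j)$. All other instances of (G) are inherited or were obtained in Step 4. The last clause of (b) is obtained by lifting and Lemma~\ref{repair}(1). For (c), use Lemma~\ref{calculus}(5), pass to a stationary free extension if there is one, lift, and apply Lemma~\ref{repair}(1). Realizations of formulas are added by extension and Lemma~\ref{repair}(1). Each of these requirements, once met, is preserved by further extensions of the chain.
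\end{proof}

\subsection{The limit models}

We use Velleman's theorem that simplified $(\omega,1)$-morasses exist \cite{Ve}. We state it in the language of Todorcevic's construction schemes; see \cite{Cr}.

\begin{Fact}\label{scheme}
There are integers $r_k<m_k$ with $m_{k+1}=2m_k-r_k$, and families $\F_k$ of $m_k$-element subsets of $\omega_1$, such that:
\begin{enumerate}
\item every finite subset of $\omega_1$ is contained in a member of some $\F_k$;
\item the intersection of two members of $\F_k$ is an initial segment of each;
\item each $H\in\F_{k+1}$ is the union of two \emph{halves} $H^0,H^1\in\F_k$, where $|H^0\cap H^1|=r_k$ and $H^0\cap H^1<H^0\setminus H^1<H^1\setminus H^0$.
\end{enumerate}
\end{Fact}

Write $F(i)$ for the element of $F$ with $i$ predecessors in $F$. Suppose $\xi\in H\in\F_l$ and $k\le l$. By repeatedly passing to a half containing $\xi$, we \emph{descend} from $H$ to a member of $\F_k$ containing $\xi$. By (2), we can descend to any $E\in\F_k$ with $E\subseteq H$. Hence each ordinal lies in a member of each $\F_k$, and each member of $\F_k$ is a half of a member of $\F_{k+1}$. The number $|\xi|_k=|F\cap\xi|$ is the same for all $F\in\F_k$ containing $\xi$.

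Applying the pigeonhole principle twice, we find $k_0$ and $i_0<j_0$ with the following property. For uncountably many $\xi$, there are uncountably many $\zeta$ such that $(\xi,\zeta)=(F(i_0),F(j_0))$ for some $F\in\F_{k_0}$. Discard the earlier families, so that $k_0=0$. Let $D^{\langle\rangle}$ be the marked chain of length $m_0$ consisting of just an anchor on level $i_0$ and a generator attached to it on level $j_0$.

Treat the nonempty sequences $s\in2^{<\omega}$ one at a time, in order of length. If $s$ has length $k+1$, obtain $D^s$ from $D^{s\res k}$ by Lemma~\ref{step}, with $r=r_k$ and with $K=K_s$ above all the intervals chosen so far. Then choose an interval $I_s=[K_s,K'_s)$ so long that the following holds for each of the finitely many instances of (b). If some $\phi_n$ fills the box, then one with $n<K'_s$ does. If $D^s_i$ contains a witness, then it contains one for some $\phi_n$ with $n<K'_s$. The intervals $I_s$ are pairwise disjoint.

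Fix $\eta\in2^\omega$, and write $D^k$ for $D^{\eta\res k}$. A descent from $H\in\F_l$ to $E\in\F_k$ determines a composite of the maps $f^\epsilon$, from $D^k$ to $D^l$. If two descents from $H$ end in members of $\F_k$ with the same first $i$ elements, then their composites agree on $D^k_i$. This follows by induction on $l$. If the descents begin with different halves, the $i$ shared elements lie in $H^0\cap H^1$. Copy the second descent into $H^0$, apply the inductive hypothesis, and use that $f^0$ and $f^1$ agree on $D^{l-1}_{r_{l-1}}$.

So we have a directed system indexed by $\bigcup_k\F_k$. Its limit is an atomic set $N_\eta$ with elementary maps $\pi_F:D^k_{m_k}\to N_\eta$ for $F\in\F_k$. The restriction of $\pi_F$ to $D^k_i$ depends only on the first $i$ elements of $F$. Put
\[
M_\delta=\bigcup\{\pi_FD^k_{|F\cap\delta|}:k<\omega,\ F\in\F_k\}.
\]
These sets are countable, increasing and continuous in $\delta$. By Lemma~\ref{step}(c), they are elementary submodels of $N_\eta\models T$. By Lemma~\ref{step}(a),
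\[
\pi_FD^k_{m_k}\text{ is free from }M_\delta\text{ over }\pi_FD^k_{|F\cap\delta|}.\tag{$\dagger$}
\]
There are generators on uncountably many levels, so $|N_\eta|=\aleph_1$.

\subsection{Proof of Proposition~\ref{additive}}

Let $\delta<\delta'$, and let $w\subseteq M_{\delta'}$ be an anchor with $w\fr_\emptyset M_\delta$. Call a frame $(B,W)$ \emph{admissible} if $B\subseteq M_\delta$, $w\subseteq W\subseteq M_{\delta'}$ and $W\fr_BM_\delta$. By $(\dagger)$, the admissible frames are directed. For $u,v\models q(x,w)$ with $uv$ free over $M_{\delta'}$, define the \emph{value} of $(u,v)$ to be the least $n$, if there is one, such that $\phi_n$ fits their box over every admissible frame. The value is at most $n$ if $\phi_n$ fills their box over one admissible frame. It is also at most $n$ if $M_\delta$ contains a witness for $\phi_n(u,v)$.

\begin{Claim}\label{values}
Let $Z\subseteq\omega_1\setminus(\delta'+1)$ be uncountable. For $\alpha\in Z$, let $u_\alpha\models q(x,w)$ in $N_\eta$ be free over $M_\alpha$. Suppose $M_\delta$ contains a witness for $\Phi(u_\alpha,u_\beta)$ whenever $\alpha\ne\beta$. Then for each $k^*$ there is an uncountable $Z'\subseteq Z$ such that, for all $\alpha<\beta$ in $Z'$, the pair $u_\alpha u_\beta$ is free over $M_{\delta'}$ and its value lies in $\bigcup_{l>k^*}I_{\eta\res l}$.
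\end{Claim}

\begin{proof}
Thin out $Z$ so that there are fixed $k\ge k^*$ and $u^*$, settled in $D^k$, with the following properties. For each $\alpha$ there is $F_\alpha\in\F_k$ containing $\delta$ and $\delta'$, with $u_\alpha=\pi_{F_\alpha}u^*$ and $w\subseteq\pi_{F_\alpha}D^k_{|\delta'|_k}$. Also, $F_\alpha\subseteq\beta$ whenever $\alpha<\beta$.

Let $i$ be largest such that $u^*$ is free over $D^k_i$. Let $\bar a$ be a basis of $D^k_{i+1}$ over $D^k_i$. By Lemma~\ref{calculus}(1), $\bar a$ and the basis of $u^*$ are not jointly independent over $D^k_i$. By exchange, $u^*$ drops from $\emptyset$ to $D^k_{i+1}\bar a$. Since $p$ is minimal and $u^*$ is settled, $\tp(u^*/D^k_{i+1})$ is stationary.

Fix $\alpha<\beta$, and put $\xi=F_\alpha(i)$ and $\zeta=F_\beta(i)$. Then $\alpha\le\xi<\beta\le\zeta$. Let $E,E'\in\F_k$ be any sets with $\xi\in E$ and $\zeta\in E'$. Put $u_E=\pi_Eu^*$ and $u_{E'}=\pi_{E'}u^*$. They are free over $M_\xi$ and $M_\zeta$ respectively. By stationarity and $(\dagger)$,
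\[
u_E\equiv_{M_{\xi+1}}u_\alpha,\qquad u_{E'}\equiv_{M_{\zeta+1}}u_\beta.\tag{1}
\]
Suppose in addition that $E\subseteq\zeta$. Then $u_\alpha$ and $u_E$ lie in $M_\zeta$. By symmetry, both are free from $M_{\xi+1}u_{E'}$ over $\pi_ED^k_{i+1}$. Stationarity gives $u_Eu_{E'}\equiv_{M_{\xi+1}}u_\alpha u_{E'}$, and so by (1),
\[
u_Eu_{E'}\equiv_{M_{\delta'}}u_\alpha u_\beta.\tag{2}
\]
Any $H\in\F_l$, $l\ge k$, that contains $\xi$ or $\zeta$ also contains $\delta$ and $\delta'$. The image under $\pi_H$ of $(D^l_{|\delta|_l},D^l_{|\delta'|_l})$ is an admissible frame that does not depend on $H$. Let $\mathbf b_l$ be the box of $(u_\alpha,u_\beta)$ over it. Later boxes are sub-boxes of earlier ones.

\emph{The first separation.} We have $|\xi|_k=|\zeta|_k$. Let $l\ge k$ be least with $|\xi|_{l+1}\ne|\zeta|_{l+1}$. Choose $H,G\in\F_{l+1}$ and halves with $\xi\in H^\epsilon$ and $\zeta\in G^{\epsilon'}$. Since $|\xi|_l=|\zeta|_l$, we must have $\epsilon\ne\epsilon'$ and $|\xi|_l\ge r_l$. Both halves contain $\delta'$, so $|\delta'|_l<r_l$.

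Descend from $H^\epsilon$ to some $E\ni\xi$ in $\F_k$. The same sequence of choices descends from $G^{\epsilon'}$ to some $E'\ni\zeta$. So there is a single $u$ in $D^l$, free over $D^l_{r_l}$, with $u_E=\pi_Hf^\epsilon u$ and $u_{E'}=\pi_Gf^{\epsilon'}u$. By (1), $\mathbf b_{l+1}$ is, up to order, a copy of a box from Lemma~\ref{step}(b) with $u=v$. Put $s=\eta\res(l+1)$. No $\phi_n$ with $n<K_s$ fits $\mathbf b_{l+1}$. If some $\phi_n$ fills it, then the value lies in $I_s$ and we are done. So assume that no $\phi_n$ fills any sub-box of $\mathbf b_{l+1}$.

\emph{The last separation.} Let $l'$ be least such that some $H\in\F_{l'+1}$ contains both $\xi$ and $\zeta$. Then $l'\ge l$, $\xi\in H^0\setminus H^1$ and $\zeta\in H^1\setminus H^0$. Also $\delta'\in H^0\cap H^1$. Descend from $H^0$ to $E\ni\xi$, and from $H^1$ to $E'\ni\zeta$. Then $E\subseteq\zeta$, and $(u_E,u_{E'})=\pi_H(f^0u,f^1v)$ for some $u,v$ that are each free over $D^{l'}_{r_{l'}}$. Put $t=\eta\res(l'+1)$.

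By Lemma~\ref{step}(b), $\mathbf b_{l'+1}$ is $K_t$-decided. Since no $\phi_n$ fills it, no $\phi_n$ with $n<K_t$ fits it. On the other hand, by (2), $M_\delta$ contains a witness for $\Phi(u_E,u_{E'})$, and $wu_Eu_{E'}$ is free from $M_\delta$. By the last clause of Lemma~\ref{step}(b) and the choice of $K'_t$, $M_\delta$ contains a witness for some $\phi_n(u_E,u_{E'})$ with $n<K'_t$. By (2) again, the value lies in $I_t$.
\end{proof}

Suppose $h:N_\eta\to N_{\eta'}$ is an isomorphism, where $\eta\res k^*\ne\eta'\res k^*$. On a club, $h$ respects the filtrations. Choose $\delta$ in this club. Choose an anchor $w$ on a level above $\delta$ with uncountably many generators attached, and then $\delta'>\delta$ in the club with $w\subseteq M_{\delta'}$. For $\alpha>\delta'$ in the club, choose generators $u_\alpha$ attached to this level, on distinct levels $\ge\alpha$. By (G), the hypotheses of Claim~\ref{values} hold. These hypotheses, and the values, are preserved by $h$. Apply the Claim first in $N_\eta$, and then to the image of the resulting family in $N_{\eta'}$. We obtain a value lying in both $\bigcup_{l>k^*}I_{\eta\res l}$ and $\bigcup_{l>k^*}I_{\eta'\res l}$. These sets are disjoint.

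Thus the $2^{\aleph_0}$ models $N_\eta$ are pairwise non-isomorphic over finitely many constants. This contradiction proves Proposition~\ref{additive}.\qed

\section{Proof of Theorem~\ref{big}}\label{final}

\subsection{Generic families}

Fix a countable $\mathfrak H\preceq H(\omega_1)$ containing $T$, $\C$, $\Theta$, $\theta$ and $p$. Let $c$ be a tuple, and let $\bar w$ be a finite family of realizations of $p$ that is free over $c$. A set $\D$ of formulas is \emph{dense at} $(c,\bar w)$ if each $B\supseteq c$ over which $\bar w$ is free can be enlarged, keeping $\bar w$ free, to contain some $z$ with $\psi(z;c,\bar w)$ for some $\psi\in\D$.

A countable family $A$ of realizations of $p$ is \emph{generic} over a countable set $M$ if:
\begin{itemize}
\item $M\cup A$ is atomic and $A$ is free over $M$;
\item whenever $\D\in\mathfrak H$ is dense at $(c,\bar w)$, with $c$ from $M$ and $\bar w$ from $A$, there is such a $z$ in $M$.
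\end{itemize}
By extension, $M$ is then a model. An $\omega$-step construction gives a one-element family that is generic over some $M$. Genericity is preserved by unions of countable chains of pairs $(M,A)$.

In the next two proofs we build an atomic type over $M\cup A$ as a union of complete formulas. Each set of formulas to which we apply genericity is definable from members of $\mathfrak H$, and so belongs to $\mathfrak H$.

\begin{Lemma}\label{absorb}
If $A\cup\{v\}$ is generic over $M$ and $v\notin A$, then $A$ is generic over some $M'\supseteq Mv$.
\end{Lemma}

\begin{proof}
An approximation is a type $\tp(d/Cv\bar w)$, with $C\subseteq M$ and $\bar w$ from $A$, such that $vd$ is tight over $C$ with the same basis as $v$. Any extension of it to larger $C$ and $\bar w$ is again an approximation. By Lemma~\ref{calculus}(1), $\bar w$ is free over $Cvd$.

Let $\D\in\mathfrak H$ be dense at a tuple from $Cvd$ and a subfamily of $\bar w$. Suppose $v\bar w$ is free over $B\supseteq C$. Then $\bar w$ is free over $Bvd$. By density and lifting, there is $d'$ meeting $\D$ with $\bar w$ free over $Bvdd'$. Choose $B'\supseteq B$ over which $vdd'$ is tight with the basis of $v$. Move $B'$ over $Bvdd'$ so that $\bar w$ is free over $B'vdd'$. Then $v\bar w$ is free over $B'$.

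The existence of such $d,d'$ depends only on $\tp(B'v\bar w)$. So by genericity we can take $B'\subseteq M$, and $\tp(dd'/B'v\bar w)$ is an approximation that meets $\D$. Meet all such requirements while exhausting $M$ and $A$. Let $M'$ consist of $Mv$ and a realization of the resulting type.
\end{proof}

\begin{Lemma}\label{twin}
Let $A$ be generic over $M$, and let $u\in A$. There are $M'\supseteq M$ and $v\notin A$ such that $A\cup\{v\}$ is generic over $M'$, and $v$ has the same type as $u$ over $M\cup(A\setminus\{u\})$.
\end{Lemma}

\begin{proof}
Let $\bar wu$ be free over $C$. Call a formula $\phi(z;x,y)$ over $C\bar w$ \emph{large at} $(C,\bar w)$ if there is a frame $(C,W)$ such that $\bar w\subseteq W$, $u$ is free over $W$, and $\phi$ sticks to $\tp(u/W)$. The true formula is large. We make two observations.

\emph{First, largeness persists to any $C'\supseteq C$ and $\bar w'\supseteq\bar w$ with $\bar w'u$ free over $C'$.} Extend the basis of $\bar w$ to a basis of $W$ by a tuple $\bar b$. It is independent over $C\bar wu$, so we can move $W\bar b$ over $C\bar wu$ to make $\bar b$ independent over $C'\bar w'u$. Then $(C',C'W\bar w')$ is a frame above $(C,W)$, and $u$ is free over $C'W\bar w'$.

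\emph{Second, large formulas can be refined.} Let $\phi$ be large at $(C,\bar w)$, with $C\subseteq M$ and $\bar w$ from $A\setminus\{u\}$. Let $\Psi$ be a set of formulas over $C\bar w$, coded in $\mathfrak H$, with the following property. Whenever $\bar wu'v'$ is free over $B\supseteq C$ and $B$ contains a witness for $\phi(u',v')$, we can enlarge $B$, keeping $\bar wu'v'$ free, to contain a witness for $\Psi(u',v')$. We claim that some $\psi\in\Psi$ is large at $(C',\bar w)$ for some $C'$ with $C\subseteq C'\subseteq M$.

By lifting, $\Psi$ fits every box above $(C,W)$ that $\phi$ fits. So $\Psi$ sticks to $\tp(u/W)$. By Proposition~\ref{additive}, some $\psi\in\Psi$ is large at $(C',\bar w)$, for some $C'\supseteq C$ over which $\bar wu$ is free. By the first observation, such a $C'$ can be found above any set containing $C$ over which $\bar wu$ is free. So genericity provides one inside $M$.

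Now build complete formulas $\phi_n(z_n;x,y)$, each implying the previous one, with $\phi_n$ over $C_n\bar w_n$ and large at $(C_{n+1},\bar w_n)$. The variable tuples $z_n$ increase, the $C_n$ exhaust $M$, and the $\bar w_n$ exhaust $A\setminus\{u\}$. To proceed from $\phi_n$, apply the second observation to the complete formulas over $C_{n+1}\bar w_{n+1}$ that imply $\phi_n$.

Since $\phi_n$ fits the box whose two points are the type of $u$, it implies that $x$ and $y$ both realize $\tp(u/C_n\bar w_n)$, and that $\bar w_nxy$ is free over $C_nz_n$. Suppose $\phi_n$ implies that some $\D\in\mathfrak H$ is dense at a tuple from $C_nz_n$ and a subfamily of $\bar w_nxy$. By lifting, the second observation still applies if we keep only those complete formulas which say that some new variables meet $\D$. Arrange that every such requirement is eventually met.

Realize $\bigcup_n\phi_n$ with $x=u$. Let $v$ be the value of $y$, and let $M'$ consist of $M$ and the values of the $z_n$.
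\end{proof}

\subsection{The final construction}

We build a continuous increasing chain $\langle(M_\alpha,A_\alpha):\alpha<\omega_1\rangle$, with $A_\alpha$ nonempty and generic over $M_\alpha$. At each step from $\alpha$ to $\alpha+1$ we apply Lemma~\ref{twin} successively to all members of $A_\alpha$. So each $u\in A_\alpha$ has a \emph{twin} in $A_{\alpha+1}\setminus A_\alpha$, with the same type as $u$ over $M_\alpha\cup(A_\alpha\setminus\{u\})$.

At a limit $\delta$ we first do the following. Choose an increasing sequence $\langle\delta_n\rangle$ cofinal in $\delta$. Let $u_0\in A_0$, and let $u_{n+1}$ be the twin of $u_n$ added at step $\delta_n$. The types
\[
\tp\bigl(u_n/M_{\delta_n}\cup(A_{\delta_n}\setminus\{u_n\})\bigr)
\]
increase with $n$, and their union is a complete type over $M_\delta\cup A_\delta$. Let $a_\delta$ realize it. For any finite $\bar w$ from $A_\delta$ we have $\bar wa_\delta\equiv_{M_{\delta_n}}\bar wu_n$ for all large $n$. Hence $A_\delta\cup\{a_\delta\}$ is generic over $M_\delta$. Use Lemma~\ref{absorb} to put $a_\delta$ into the model, and then add the twins.

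Let $N=\bigcup M_\alpha$ and $P_\alpha=\{\tp(u/N):u\in A_\alpha\}$. If $\alpha<\delta$ and $n$ is least with $\alpha\le\delta_n$, then $u_n\in A_\alpha$ and $a_\delta\equiv_{M_\alpha}u_n$. On the other hand, Lemma~\ref{split} and genericity give $a_\delta\not\equiv_{M_\delta}u$ for every $u\in A_\delta$. So Lemma~\ref{ladder} applies, and $\At$ has $2^{\aleph_1}$ models of size $\aleph_1$. This contradicts the assumption made in Section~\ref{indep}, and proves Theorem~\ref{big}.\qed

\subsection{Consequences}

We recall a standard fact. Suppose $\At$ is $\omega$-stable, $M$ is a countable model, and $Md$ is atomic. The types over $Md$ that are realized in atomic sets form a countable dense $G_\delta$ in the Stone space. So the isolated types are dense, and there is a model constructible over $Md$.

\begin{Remark}\label{earlier}
By \cite{BLS25}, $\At$ fails to be ranked exactly when there are $M_0\preceq M_1\preceq\cdots\preceq\C$, a tuple $d$, and $c_n\in M_{n+1}\cap\pcl(M_nd)\setminus M_n$ for each $n$. This is incompatible with $\omega$-stability. Indeed, $\tp(d/\bigcup_kM_k)$ would not split over some finite subset of some $M_n$. A model constructible over $M_nd$ contains $c_n$, so $\tp(c_n/M_nd)$ is isolated. By non-splitting, it is realized in $M_n$, which is absurd.

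Ranked classes have dense pseudo-minimal types \cite{BLS25}, and $\omega$-stable classes are pcl-small \cite{LS}. Thus Theorem~\ref{big} applies under each of the earlier hypotheses listed in the Introduction.
\end{Remark}

A \emph{Vaughtian pair} is a proper extension $M\prec M'$ of countable models in which some formula over $M$ that is not pseudo-algebraic gains no new solutions.

\begin{Corollary}
$\At$ is $\aleph_1$-categorical if and only if it has an uncountable model, is $\omega$-stable, and has no Vaughtian pair. Hence $\aleph_1$-categoricity of a complete sentence of $L_{\omega_1,\omega}$ cannot be changed by forcing.
\end{Corollary}

\begin{proof}
Categoricity implies $\omega$-stability by Theorem~\ref{big}. Iterating a Vaughtian pair $\omega_1$ times gives a model of size $\aleph_1$ in which some formula that is not pseudo-algebraic has only countably many solutions. A union of chains argument gives a model with no such formula. So categoricity excludes Vaughtian pairs.

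The converse is the familiar Baldwin--Lachlan argument; compare \cite{Ba12}. The unrealized atomic 1-types over $\C$ form a nonempty countable Polish space, so some formula $\varphi(x,c)$ belongs to exactly one of them. The same holds over any countable model containing $c$. Let $N,N'$ be models of size $\aleph_1$, with a copy of $c$ named in each. Since there is no Vaughtian pair, $\varphi$ has uncountably many solutions in each. An isomorphism between countable submodels extends to any new solution of $\varphi$, and then to constructible models. In $\omega_1$ back-and-forth steps we obtain an isomorphism between submodels containing all the solutions. By L\"owenheim--Skolem and the absence of Vaughtian pairs, these submodels are $N$ and $N'$.

Finally, there is an uncountable model exactly when $\C$ has a proper elementary submodel. This statement, the existence of a Vaughtian pair, and the existence of a perfect set of atomic types over $\C$ are each $\Sigma^1_2$ in $T$. So they are absolute by Shoenfield's theorem.
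\end{proof}

\end{document}
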